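\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\tv}{\tilde v}
\newcommand{\ta}{\tilde a}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the Existence of Bound States in the Continuum\\ for the Hydrogen Atom in a Uniform Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bound states in the continuum (BICs) usually owe their existence to a symmetry that separates them from the scattering states. In 1985, Friedrich and Wintgen predicted from quantum-defect theory that the hydrogen atom in a uniform magnetic field has BICs of another kind, which share all their quantum numbers with the continuum and arise from destructive interference. The existing proofs for this mechanism concern model problems. In this paper, we prove the prediction for the full three-dimensional Coulomb Hamiltonian. For every sufficiently large $|m|$ and for either parity, there are at least $|m|^{3/2-o(1)}$ field strengths, of order $|m|^{-3}\log^4|m|$, at which the sector with angular momentum $m$ has an eigenvalue strictly between its two lowest Landau thresholds. No coupling is neglected and no genericity condition is assumed.
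\end{abstract}

\section{Introduction}

A bound state in the continuum (BIC) is a square-integrable eigenfunction whose eigenvalue lies inside the essential spectrum. The first example, due to von Neumann and Wigner~\cite{vNW}, used an oscillating potential designed for the purpose. Stillinger and Herrick~\cite{SH} extended the construction and raised the question of such states in real atoms and molecules. Today BICs are studied in quantum mechanics, acoustics and optics, mainly because the systems close to one with a BIC have resonances of arbitrarily small width~\cite{Hsu,Sadreev}.

For the hydrogen atom in a uniform magnetic field, some embedded eigenvalues are easy to find. The angular momentum $m$ about the field axis and the parity along that axis are conserved, and a discrete eigenvalue of one sector may lie in the continuous spectrum of another~\cite{AHS,BBR}. These BICs are protected by symmetry. Within a single sector the situation is different. The transverse motion is quantized into Landau channels, each channel carries a Rydberg series, and the Coulomb potential couples all the channels. A Rydberg state of an excited channel is then expected to autoionize. For axisymmetric potentials, the conversion of such states into resonances has been studied under a Fermi golden rule condition~\cite{ABBFR}.

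Friedrich and Wintgen~\cite{FW1} observed that there should be exceptions. Using quantum-defect theory, they found that resonances belonging to two closed Coulombic channels can interfere so that one width is exactly zero, and they proposed the hydrogen atom in a uniform magnetic field as a physical realization. Their general formulation of the mechanism~\cite{FW2} has since been used to interpret BICs in many wave systems.

Rigorous results on Friedrich--Wintgen BICs are recent. Yu and Lu~\cite{YuLu} proved their existence for three weakly coupled Schr\"odinger equations on a half-line. Their potential is constant outside a bounded interval, and a transversal level crossing and nonzero couplings to the open channel are hypotheses. A cavity with a thin waveguide opening is treated in~\cite{ZLL}, and single-resonance BICs of Schr\"odinger systems in~\cite{YuLu2}. Yuan and Lu~\cite{YuanLu} proved that a given generic BIC of a periodic dielectric structure survives symmetric perturbations. To our knowledge, the original prediction for hydrogen has remained unproved. This system has infinitely many long-range channels and no adjustable coupling constant. Moreover, a narrow resonance from a high channel can remove a BIC found in any truncated model.

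In this paper, we prove that the hydrogen atom has such BICs in every sector with sufficiently large $|m|$. The precise statement is Theorem~\ref{thm:main}. For large $|m|$ the problem is semiclassical, and the coupling of the low channels is governed by the exponentially small splitting of one classical orbit. In Section~3 we show that this splitting is not zero. In Section~4 we choose the field so that the coupling is a small power of $1/|m|$, and we estimate the exact coupled-channel equations. In Section~5 we find intervals of field strength that are free of resonances from the high channels. In Section~6 we follow \cite{YuLu,YuanLu} in treating the energy and one parameter as unknowns, to be determined by real solvability conditions. We solve these conditions by a topological argument instead of a power series.

\section{Bound states in the continuum and Landau channels}

\subsection{Basic equations}

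In atomic units, the Hamiltonian for a field of strength $B>0$ is
\[
H=\tfrac12(-\ii\nabla+\mathbf A)^2-\frac1{|\mathbf x|},\qquad \mathbf A=\tfrac B2(-x_2,x_1,0).
\]
Let $(\rho,\varphi,z)$ be cylindrical coordinates and $r=(\rho^2+z^2)^{1/2}$. On functions $\rho^{-1/2}u(\rho,z)e^{\ii m\varphi}$, it acts as
\[
H_m=-\tfrac12(\partial_\rho^2+\partial_z^2)+\frac{m^2-1/4}{2\rho^2}+\frac{B^2\rho^2}{8}+\frac{mB}{2}-\frac1r .
\]
We fix a parity in $z$. Thus we work in $L^2(\{\rho>0,\ z>0\})$, with a Neumann or a Dirichlet condition at $z=0$. Its inner product and norm are denoted by $(\cdot,\cdot)$ and $\|\cdot\|$, and we may take all functions in it to be real.

The Landau thresholds are $\cE_n=B\,(n+(|m|+m+1)/2)$, $n\ge0$. The Coulomb term is relatively compact, so the essential spectrum is $[\cE_0,\infty)$ for both parities~\cite{AHS}. We look for an eigenvalue in $(\cE_0,\cE_1)$. Only channel $0$ is open there, and it has the same symmetry as the eigenfunction.

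\subsection{Scaling}

Let $|m|$ be large, and put
\[
h=(4m^2-1)^{-1/2},\qquad \eps=h^{1/2},\qquad \kappa=h^{3/2}B^{-1/2},\qquad \delta=\kappa^{1/2}.
\]
If lengths are measured in units of $(Bh)^{-1/2}$, then $H_m=(B/h)(P+1/4)+mB/2$, where
\begin{equation}\label{eq:P}
P=-\frac{h^2}2(\partial_\rho^2+\partial_z^2)+W,\qquad W=U(\rho)-\frac\kappa r,\qquad U(\rho)=\frac18\Bigl(\rho-\frac1\rho\Bigr)^2 .
\end{equation}
Varying $B$ is the same as varying $\kappa$. Note that $U(1+y)=y^2/2+O(y^3)$.

\subsection{Landau channels}

The operator $P_\perp=-\frac{h^2}{2}\partial_\rho^2+U$ has the eigenvalues $e_n=e_0+nh$, with $e_0=h/2+O(h^2)$. Its normalized eigenfunctions $\phi_n$ are multiples of $\rho^{|m|+1/2}e^{-\rho^2/4h}L_n^{|m|}(\rho^2/2h)$. Let $Y=(\rho^2-1)/2$. For a suitable choice of signs, the Laguerre recurrence reads
\begin{equation}\label{eq:tri}
Y\phi_n=Y_{n+1}\phi_{n+1}+2e_n\phi_n+Y_n\phi_{n-1},\qquad Y_n=h\sqrt{n(n+|m|)}=\eps\sqrt{n/2}\,(1+O(h)).
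\end{equation}
For fixed $n$ and $j$ we have $\|Y^j\phi_n\|=O(\eps^j)$ and $\|\phi_n'\|=O(1/\eps)$. On $|\rho-1|\ge\eps^{9/10}/2$, the function $\phi_n$ and its first two derivatives are $O(h^\infty)$ in $L^2$. We write $\Pi_nu(z)=\int u\phi_n\,d\rho$, and $\Pi$ denotes the orthogonal projection onto channels $0$ and $1$.

\section{Classical orbit: splitting and conformal coordinates}

In this section, we study the zero-energy orbit of the potential $W$ that has no cyclotron motion at $z=+\infty$. The only parameter is $\delta$, which is small. The letters $c,C$ denote positive constants, $a\asymp b$ means $cb\le a\le Cb$, and $a\lesssim b$ means $a\le C\delta^{-C}b$. We also write $\jb s=(1+|s|^2)^{1/2}$.

\subsection{Existence}

Let $q=(1+z^2)^{1/2}$, and define
\begin{equation}\label{eq:t0}
t=\int_0^z(q/2)^{1/2}\,dz,\qquad t_0=2^{-1/2}\int_0^1(1-y^2)^{1/4}\,dy .
\end{equation}
This is a Schwarz--Christoffel map of $\re z>0$ onto a polygon with interior angles $5\pi/4$ at $\pm\ii t_0$. Hence $z(t)$ is holomorphic in $\{\re t>0\}\cup\{|\im t|<t_0\}$ and odd in the strip. Let $d=d(t)$ be the distance from $t$ to $\{\pm\ii t_0\}$. Then $|q|\asymp d^{2/5}$ for $d\le1$, and $|q|\asymp d^{2/3}$ for $d\ge1$.

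A dot denotes the derivative in the physical time $\tau$. Put $X=(X_1,X_2)=(\rho-1,\dot\rho)$. At zero energy and for $\dot z>0$, we have $\dot t=\delta\Lambda$ and
\begin{equation}\label{eq:red}
\delta\Lambda X_1'=X_2,\qquad \delta\Lambda X_2'=-U'(\rho)-\frac{\kappa\rho}{r^3},\qquad \Lambda^2=\frac qr-\frac{q\,(2U+X_2^2)}{2\kappa},
\end{equation}
where $X'=dX/dt$ and $r^2=q^2+2X_1+X_1^2$. For a large constant $R_0$, let
\[
\Omega=\{\re t>R_0\delta\}\cup\{|\im t|<t_0-R_0\delta,\ \re t>|\im t|-t_0\}.
\]

\begin{lemma}\label{lem:orbit}
System \eqref{eq:red} has a holomorphic solution on $\Omega$ that is real for real $t$ and satisfies
\[
|X-(-\kappa q^{-3},0)|\le C\kappa|q|^{-3}\delta/d,\qquad |\Lambda-1|\le C\kappa/d^2 .
\]
\end{lemma}

\begin{proof}
Write \eqref{eq:red} as $\delta X'=\mathsf AX-(0,\kappa q^{-3})+\mathcal R(t,X)$, where $\mathsf AX=(X_2,-X_1)$ and $\mathcal R(t,0)=0$. Since $|q|^{-3}+|q|^{-5}\asymp d^{-2}$ and $d\ge R_0\delta$, we find
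\begin{equation}\label{eq:lip}
|\Lambda-1|+|\partial_X\mathcal R|\le C\kappa/d^2\qquad\text{for } |X|\le C\kappa|q|^{-3}.
\end{equation}
The function $X^0=-\kappa(q^{-3},\delta(q^{-3})')$ solves the system up to a residual $O(\kappa^2|q|^{-3}d^{-2})$. We invert $\delta\partial_t-\mathsf A$ by integrating along the ray $t+[0,\infty)$. This ray lies in $\Omega$, and $e^{\mathsf Ax/\delta}$ is unitary for real $x$. The integral of $|q|^{-3}d^{-2}$ over the ray is at most $C|q|^{-3}d^{-1}$, evaluated at $t$. The resulting equation for $X-X^0$ is therefore a contraction, with constant $C/R_0$, on a ball $|X-X^0|\le C\kappa|q|^{-3}\delta/d$.
\end{proof}

\subsection{Splitting}

The orbit meets $z=0$ with the radial velocity $\sigma=X_2(0)$. The reflected function $X^\sharp(t)=(X_1(-t),-X_2(-t))$ also solves \eqref{eq:red}, and $X=X^\sharp$ if and only if $\sigma=0$.

To bound $\sigma$ from below, we use the inner equation and the continuation along the imaginary axis, as in Kruskal and Segur~\cite{KS} and Amick and McLeod~\cite{AM}. The obstruction comes from positivity in the Borel plane. A related sign argument, for a cubic inner equation, appears in~\cite{BGP}.

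\begin{lemma}\label{lem:split}
For small $\delta$,
\[
|\sigma|\asymp\delta^{4/5}e^{-t_0/\delta},\qquad |X-X^\sharp|\le C|\sigma|e^{|\im t|/\delta}\quad\text{on }\Omega\cap(-\Omega).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:lip}, the difference $\Xi=X-X^\sharp$ satisfies $\delta\Xi'=(\mathsf A+O(\kappa/d^2))\Xi$, and $\Xi(0)=(0,2\sigma)$. We integrate first along the imaginary axis and then horizontally. The integral of $\delta/d^2$ on this path is $O(1/R_0)$, so Gronwall's inequality gives the second estimate. It also gives
\[
e^{-y/\delta}(\Xi_1+\ii\Xi_2)(\ii y)=2\ii\sigma\,(1+O(1/R_0)),\qquad 0\le y<t_0-R_0\delta .
\]
At $y=t_0-2R_0\delta$ we have $|\Xi|\le C\delta^{4/5}$ by Lemma~\ref{lem:orbit}. This proves the upper bound for $\sigma$.

Suppose the lower bound fails, so that $|\sigma|\delta^{-4/5}e^{t_0/\delta}\to0$ along a sequence $\delta\to0$. Put $\zeta=\ii(t-\ii t_0)/\delta$. Then $\delta^{-4/5}q^2$ converges to a positive multiple of $\zeta^{4/5}$. By Montel's theorem, along a subsequence $\delta^{-4/5}X$ converges on $\{\re\zeta>R_0,\ \im\zeta>-\re\zeta\}$, and $\delta^{-4/5}X^\sharp$ converges on the conjugate region. The two limits agree on the overlap, by the second estimate. They therefore define one solution on the whole half-plane $\re\zeta>R_0$, and its first component is real for real $\zeta$.

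The limit of $\Lambda$ is $1+O(|\zeta|^{-2})$. Hence $dx=d\zeta/\Lambda=\ii\,d\tau$ defines a conformal variable $x=\zeta+O(1/|\zeta|)$, whose range contains a right half-plane. Let $v$ and $w$ be the limits of $-\delta^{-4/5}X_1$ and $\delta^{-4/5}r^2/2$. At zero energy,
\[
\tfrac12(r^2)\ddot{}=\kappa/r-2U-\rho U',\qquad \ddot\rho=-U'-\kappa\rho/r^3 .
\]
In the limit, these equations become
\begin{equation}\label{eq:inner}
w_{xx}=-v,\qquad v-v_{xx}=f:=(2w)^{-3/2}.
\end{equation}
Let $g=(2w)^{-5/2}$. By Lemma~\ref{lem:orbit}, each of $v,f,g$ has the form $cx^{-\beta}(1+O(1/|x|))$ in a right half-plane, with $c>0$ and $\beta=6/5,\,6/5,\,2$, respectively. They are thus the Laplace transforms of real continuous functions $\hat v,\hat f,\hat g$ of $p\ge0$, which are positive for small $p>0$. From \eqref{eq:inner}, $w_x\to0$ and $-f_x=3w_xg$, we obtain
\begin{equation}\label{eq:borel}
(1-p^2)\hat v=\hat f,\qquad p\hat f=3\,(\hat v/p)*\hat g .
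\end{equation}
In particular $\hat f(1)=0$. Let $p_1\le1$ be the first positive zero of $\hat f$. Then $\hat v>0$ on $(0,p_1)$.

For a suitable real constant $C_1$, the function
\[
\tilde w(x)=C_1+\int_0^{p_1}(1-e^{-xp})\,\hat v(p)\,p^{-2}\,dp
\]
satisfies $w-\tilde w=O(e^{-p_1\re x})$. It is positive for large $x$, and its derivative is completely monotone. So $(2\tilde w)^{-5/2}$ is completely monotone for large $x$, and by Bernstein's theorem it is the Laplace transform of a nonnegative measure~\cite[Chapters 1 and 3]{SSV}. It differs from $g$ by $O(|x|^{-2}e^{-p_1\re x})$, and the inverse transform of this difference vanishes on $[0,p_1]$. Hence $\hat g\ge0$ on $[0,p_1]$. The second identity in \eqref{eq:borel} now gives $\hat f(p_1)>0$, which is a contradiction.
\end{proof}

\subsection{Conformal coordinates}

We identify the point $(\rho,z)$ with $z+\ii\rho$. For a holomorphic function $G$, put $G^*(w)=\overline{G(\bar w)}$ and $G^\sharp(w)=-G^*(-w)$. The next lemma separates the variables near the orbit to second order. It is a conformal version of the usual construction of Gaussian beams~\cite{BB}.

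\begin{lemma}\label{lem:conf}
There is a holomorphic function $G$ on $\{\re w>-c,\ |\im w|<c(1+|\re w|)\}$ with the following properties.
\begin{itemize}
\item[(a)] For real $s$, $G(s)$ parametrizes the orbit, and $\re G(0)=0$. Moreover, $G'=1+O(\kappa\jb w^{-3})$ and $(G-G^*)/2\ii=1+O(\kappa\jb w^{-3})$.
\item[(b)] The function $Q(s,y)=(|G'|^2\,W\circ G)(s+\ii y)$ has the expansion $Q=V(s)+y^2/2+O(y^3)$.
\item[(c)] $|G-G^\sharp|\lesssim|\sigma|e^{C|\im w|/\delta}$ for $|w|\le c$.
\end{itemize}
\end{lemma}

\begin{proof}
The normal displacement $\nu$ of neighboring zero-energy orbits satisfies Hill's equation~\cite{Whit}
\[
\ddot\nu+\mathcal K\nu=0,\qquad \mathcal K=\partial_\nu^2W-6k^2W,
\]
where $k$ is the curvature of the orbit. We work on the domains $\Omega_\lambda=\{\re t>-\lambda t_0,\ |\im t|<\lambda(\re t+t_0)\}\subset\Omega$, with $\lambda<1$. On $\Omega_{0.9}$, Lemma~\ref{lem:orbit} and Cauchy's estimates give $\mathcal K=1+O(\kappa\jb t^{-2})$.

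Volterra iteration along horizontal rays yields a solution with $(\nu,\dot\nu)=e^{\ii t/\delta}((1,\ii)+O(\delta/\jb t))$. The function $\Gamma=\dot\nu/\nu=\ii+O(\delta/\jb t)$ solves $\delta\Lambda\Gamma'+\Gamma^2+\mathcal K=0$. Applying Cauchy's estimate to $\Gamma'$ in this equation, we get $\Gamma=\ii+O(\kappa\jb t^{-2})$ on $\Omega_{0.8}$.

Define $b$ by $b^{-2}=(\Gamma-\Gamma^*)/2\ii$. For real $t$, the Wronskian gives $\nu=be^{\ii\vartheta}$ with $\dot\vartheta=b^{-2}$. Let $l$ be the arc length of the orbit from $z=0$, and define $s$ by $ds=dl/b$. Let $G$ be the holomorphic continuation of $z+\ii\rho$ as a function of $s$. Since $\jb t^{2}\asymp\jb z^{3}$, we have $ds/dz=1+O(\kappa\jb z^{-3})$, and (a) follows. Note that $|G'(s)|=b$.

The map $G$ takes the zero-energy orbits of $Q$ to those of $W$, and the two times are related by the factor $|G'|^2$. The line $y=0$ is an orbit of $Q$, so $Q_y(s,0)=0$. On this line the time is $\vartheta$, and $y=\nu/b=e^{\ii\vartheta}$ solves the linearized equation $y_{\vartheta\vartheta}+Q_{yy}y=0$. Hence $Q_{yy}(s,0)=1$, which proves (b).

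The function $\Gamma^\sharp$ solves the Riccati equation with the coefficients $\Lambda(-t)$ and $\mathcal K(-t)$. By Lemma~\ref{lem:split}, the difference $\Xi=\Gamma-\Gamma^\sharp$ satisfies
\[
|\delta\Xi'+2\ii\Xi|\le C\kappa|\Xi|+C\delta^{-C}|\sigma|e^{|\im t|/\delta}.
\]
We integrate from $t=3\ii t_0/4$ down to $0$, the direction in which homogeneous solutions decay. This gives $|\Xi(0)|\lesssim e^{-3t_0/2\delta}+|\sigma|\lesssim|\sigma|$, by the lower bound for $\sigma$. Integrating outward from $0$, we get $|\Xi|\lesssim|\sigma|e^{2|\im t|/\delta}$ for $|t|\le t_0/2$. The same bound follows for $b(t)-b(-t)$ and for $s(t)+s(-t)$. Together with Lemma~\ref{lem:split}, this proves (c).
\end{proof}

\section{Coupled-channel equations: estimates}

In this section, we project the equation $(P-E)u=f$ onto channels attached to the classical orbit. We show that the couplings among the low channels have an explicit leading term.

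\subsection{Parameters}

Let $\eta_0\in(0,1/10]$ be the absolute constant chosen in the proof of Lemma~\ref{lem:amp}, and fix $\eta\in(0,\eta_0/2]$. Put
\begin{equation}\label{eq:k0}
\delta_0=\frac{t_0}{(1+\eta/2)\log(1/h)},\qquad \kappa_0=\delta_0^2,\qquad I=[\kappa_0,\ \kappa_0(1+\delta_0)].
\end{equation}
For $\kappa\in I$ we have $e^{-t_0/\delta}\asymp\eps^{2+\eta}$, and $\lesssim$ now allows powers of $\log(1/h)$. \emph{From here on, $O(a)$ denotes a quantity whose size is $\lesssim a$.} The symbols $\asymp$ and $o(1)$, as $h\to0$, keep their usual meaning. Channel indices are bounded independently of $h$. We use the scales
\[
Z=\frac{\kappa_0}h,\qquad T=\frac{\kappa_0}{h^{3/2}},\qquad D=\frac hT,\qquad S=\eps^{-19/10},\qquad \ell=\eps^{1/10},\qquad E_*=e_1-h\eps .
\]
Up to logarithms, $Z$, $T$ and $D$ equal $\eps^{-2}$, $\eps^{-3}$ and $h\eps^3$. At the energy $E_*$, they give the turning point, the period and the level spacing of channel $2$.

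Fix $\kappa_*\in I$, and let $G,Q,V,b,\sigma$ be the objects of Section~3 for $\kappa=\kappa_*$. We consider only pairs $(\kappa,E)$ with
\begin{equation}\label{eq:adm}
|\kappa-\kappa_*|\le C\kappa_0/T,\qquad |E-E_*|\le CD .
\end{equation}
Finally, put
\[
\alpha=\frac{b(0)\,\sigma}{2\sqrt2\,\eps},\qquad \gamma=\eps^{1+\eta_0},\qquad \gamma_2=\eps^{1+2\eta/3},\qquad \gamma_1=\eps^{1+\eta/3}.
\]
By Lemma~\ref{lem:split}, $\eps^{1+\eta}\lesssim|\alpha|\lesssim\eps^{1+\eta}$. So each of $\gamma,|\alpha|,\gamma_2,\gamma_1,\eps$ is smaller than the next by a factor $O(\eps^{\eta/3})$.

\subsection{Channel equations}

We first make the coordinates compatible with the boundary $z=0$. On the tube $s\ge0$, $|y|\le\eps^{9/10}$, let $w=s+\ii y$ and
\[
\tG=G-\tfrac12\chi(s)\,(G-G^\sharp)(w)\operatorname{erfc}(w/\ell),
\]
where $\chi$ is a smooth cutoff that equals $1$ for $s\le c/4$ and $0$ for $s\ge c/2$. Near $s=0$, the map $\tG$ is holomorphic and $\tG=\tG^\sharp$, so it preserves the boundary condition. It is conformal up to an error $O(h^\infty)$ supported in $c/4\le s\le c/2$. By Lemma~\ref{lem:conf}(c) and $G(0)=G^\sharp(0)$,
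\begin{equation}\label{eq:tG}
|\partial^j(\tG-G)|\lesssim|\sigma|\,\ell^{1-j}\,\mathsf g(s),\qquad \mathsf g(s)=e^{-s^2/2\ell^2}.
\end{equation}
Let $J=|\partial_s\tG|^2=1+O(\jb s^{-3})$. Let $\hat\phi_n(y)$ be $\phi_n(1+y)$ times a smooth cutoff that equals $1$ for $|y|\le\eps^{9/10}/2$ and is supported in the tube. We define
\[
u_n(s)=\int u(\tG(s,y))\,\hat\phi_n(y)\,dy,\qquad (I_ng)(\tG(s,y))=g(s)\,\hat\phi_n(y),
\]
with $I_ng=0$ outside the tube. Far from the nucleus, these channels are close to the Landau channels.

\begin{lemma}\label{lem:comp}
For $1\le S'\le4Z$,
\[
\|u_n-(\Pi_nu)(\re G(\cdot))\|_{L^2(S',\infty)}\lesssim S'^{-3}\eps^{-11/10}\,(\|u\|+\|h\partial_zu\|).
\]
For $S'\asymp Z$, the factor on the right is $O(\eps^{49/10})$.
\end{lemma}

\begin{proof}
For $s\ge1$ we have $G(s+\ii y)=\re G(s)+O(s^{-3}|y|)+\ii(1+y+O(s^{-3}))$. The shift in $z$ contributes $S'^{-3}\eps^{9/10}\|\partial_zu\|$. After the change of variable from $y$ to $\rho$, the shift in $\rho$ contributes $S'^{-3}\|\phi_n'\|\,\|u\|$.
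\end{proof}

Let $u$ be in the domain of $P$, and let $f=(P-E)u$. We multiply this equation by $J\hat\phi_n$ and integrate in $y$. The result is
\begin{equation}\label{eq:chan}
L_nu_n=f_n-F_n,\qquad L_n=-\tfrac{h^2}2\partial_s^2+\bigl[J\,(W\circ\tG-E)\bigr]_{y=0}+e_n .
\end{equation}
Here, for the source only, $f_n$ means $(Jf)_n$. The coupling term is $F_n=(Ru)_n$, with
\[
R=J\,(W\circ\tG-E)-\bigl[J\,(W\circ\tG-E)\bigr]_{y=0}-U(1+y),
\]
plus an error of $L^2$ norm $O(h^\infty)(\|u\|+\|Pu\|)$. This error comes from the cutoffs, and is bounded by interior elliptic estimates.

Let $Y=y+y^2/2$ and $\varrho(s)=\jb s^{-3}+\ell^{-1}\mathsf g(s)$. Lemma~\ref{lem:conf}, \eqref{eq:adm} and \eqref{eq:tG} give $|\partial_y^jR|\lesssim\varrho\,\ell^{-j}$ and
\begin{equation}\label{eq:R}
R=(r_0+hr_1)\,Y+r_3Y^3+R',\qquad \|R'\hat\phi_n\|_{L^2(dy)}\lesssim h\eps^{19/10}\varrho(s).
\end{equation}
The coefficients are as follows:
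\begin{itemize}
\item $r_0=\partial_y(J\,W\circ\tG)(s,0)$, taken at $\kappa=\kappa_*$, is $O(|\sigma|\ell^{-1}\mathsf g)$;
\item $r_1=-(E/h)\,\partial_y|G'|^2(s,0)$ is $O(\jb s^{-3})$;
\item $r_3$, the coefficient of $y^3$ in $Q-U(1+y)$, is $O(\jb s^{-3})$.
\end{itemize}
The bounds for $r_1$ and $r_3$ hold in a complex strip. It follows that $\|R\hat\phi_n\|_{L^2(dy)}\lesssim h\eps\varrho$.

\subsection{Uncoupled solutions}

Put $p=(-2V)^{1/2}$ and $\vartheta(s)=\int_0^sds/p$. Let $v_n,\tv_n$ be the solutions of $L_nv=0$ with the following values of $(v,hv')$ at $s=0$. In the even case they are $(p^{-1/2},0)$ and $(0,p^{1/2})$. In the odd case they are $(0,p^{1/2})$ and $(-p^{-1/2},0)$. Thus $v_n$ satisfies the boundary condition, and $h(v_n\tv_n'-v_n'\tv_n)=1$. For $n=1,2$, we write the decaying solution as
\[
\psi_n=\cos\theta_n\,v_n+\sin\theta_n\,\tv_n,\qquad \theta_n=\theta_n(\kappa,E).
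\]
We put $T_1=T\eps^{-3/2}$ and $T_2=T$.

\begin{lemma}\label{lem:wkb}
The following statements hold.
\begin{itemize}
\item[(a)] We have $|v_n|+|\tv_n|\lesssim\jb s^{1/4}$ for $s\le Z/(20+n)$, and for $s\le4Z$ if $n\le1$. Moreover,
\[
\|av_n+\ta\tv_n\|^2_{L^2(0,Z/(20+n))}\asymp T(a^2+\ta^2).
\]
For $n=0$ and $s\ge Z$, both solutions are $O(\eps^{-1/2})$, their derivatives are $O(\eps^{-3/2})$, and $\int_Z^{2Z}v_0^2\asymp T$.
\item[(b)] For $s\le1/\ell$, there is a phase $\Phi$ with $\Phi'=(2+o(1))p$ such that
\[
2p\,v_nv_{n'}=\cos((n-n')\vartheta)\pm\cos(\Phi/h)+O(\eps).
\]
\item[(c)] For $n=1,2$, we have $\|\psi_n\|^2\asymp T_n$. In the variable $x=s(e_n-E)/\kappa$, the measure $\psi_n^2\,ds/\|\psi_n\|^2$ converges to $\frac2\pi(1/x-1)^{-1/2}dx$ on $(0,1)$, under which $1/x$ has mean $2$. Also $\psi_2=O(h^\infty e^{-s})$ for $s\ge2Z$, and
\begin{equation}\label{eq:theta}
\partial_E\theta_n\asymp T_n/h,\qquad \kappa\,\partial_\kappa\theta_n=(2+o(1))(e_n-E)\,\partial_E\theta_n .
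\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Write $L_n=-\frac12(h^2\partial_s^2+p_n^2)$. Then $p_n^2=(2+o(1))\kappa/\jb s-2(e_n-E)$. Each derivative gains a factor $\jb s^{-1}$, apart from the small term controlled by \eqref{eq:tG}. In the ranges of (a), and up to half of the turning point, the error-control integral $h\int p_n^{-1/2}|(p_n^{-1/2})''|\,ds$ is $O(h)$. The Liouville--Green approximation~\cite[Chapter 6]{Olver} then gives (a). It also gives (b), because $(p_n-p_{n'})/h=2(n'-n)/(p_n+p_{n'})$.

In the variable $x$, the equation is semiclassical with the parameter $h(e_n-E)^{1/2}/\kappa\to0$. Its potential converges with all derivatives to $1-1/x$, away from $x=0$. There is one simple turning point, and the uniform Airy approximation~\cite[Chapter 11]{Olver} gives the assertions on $\psi_n$. Differentiating $L_n\psi_n=0$ and using Green's formula, we get
\[
\partial_E\theta_n=\frac2h\int J(s,0)\,\psi_n^2\,ds,\qquad \partial_\kappa\theta_n=\frac2h\int\frac{J(s,0)}{|\tG(s,0)|}\,\psi_n^2\,ds .
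\]
The region $x\le x_0$ contributes a fraction at most $C\sqrt{x_0}$ of the second integral. Hence \eqref{eq:theta} follows.
\end{proof}

\subsection{Amplitudes}

We measure the size of $u$ by
\begin{equation}\label{eq:N}
\cN=\cN(u)=T^{-1/2}\Bigl(\|u\|_{z\le Z/16}+D^{-1}\|f\|_{z\le Z/16}+\eps^{3/4}(\|u\|+\|Pu\|)\Bigr).
\end{equation}
Define $a_n(s)$ and $\ta_n(s)$ by $(u_n,u_n')=a_n(v_n,v_n')+\ta_n(\tv_n,\tv_n')$, and put $c_n=a_n(0)$. Then $\ta_n(0)=0$, and
\begin{equation}\label{eq:voc}
a_n'=\frac2h(f_n-F_n)\,\tv_n,\qquad \ta_n'=\frac2h(F_n-f_n)\,v_n .
\end{equation}

\begin{lemma}\label{lem:amp}
We have $|a_n|+|\ta_n|\lesssim\cN$ for $s\le Z/(20+n)$. Moreover,
\begin{gather}
\int_0^S|F_n|\jb s^{1/4}ds\lesssim h\eps\cN,\qquad \|\min(s,h^{-20})^3F_n\|_{L^2(S,\infty)}\lesssim h\eps^{1/4}\sqrt T\,\cN,\label{eq:F}\\
\int_0^SF_nv_n\,ds=h\alpha\bigl(\sqrt n\,c_{n-1}+\sqrt{n+1}\,c_{n+1}\bigr)+O(h\gamma\cN).\label{eq:row}
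\end{gather}
\end{lemma}

\begin{proof}
The second bound in \eqref{eq:F} follows from $\|R\hat\phi_n\|\lesssim h\eps\varrho$. In particular,
\begin{equation}\label{eq:tail}
h^{-1}\sqrt{T_1}\,\|F_n\|_{L^2(S,\infty)}\lesssim\eps^{11/5}\cN .
\end{equation}
Let $A_n=\sup_{s\le S}(|a_n|+|\ta_n|)$. By Taylor's formula in $Y$ and \eqref{eq:tri}, the function $R\hat\phi_n$ is a combination of $\hat\phi_0,\dots,\hat\phi_{n+20}$ with coefficients $O(h\eps\varrho)$, up to an error $O(\eps^{18}\varrho)$. Since $\int\varrho\jb s^{1/2}ds\lesssim1$, this gives
\[
\int_0^S|F_n|\jb s^{1/4}ds\lesssim h\eps\Bigl(\cN+\max_{n'\le n+20}A_{n'}\Bigr).
\]
By \eqref{eq:voc}, the amplitudes vary on $[0,Z/(20+n)]$ by at most $O(\cN+\eps\max A_{n'})$. Comparing with the $L^2$ norm of $u_n$ on this interval, and using Lemma~\ref{lem:wkb}(a), we find that the amplitudes themselves obey this bound. Hence
\[
A_n\lesssim\cN+\eps\max_{n'\le n+20}A_{n'} .
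\]
If we estimate $F_n$ directly by $\|u\|$, the same argument gives $A_n\lesssim\eps^{-2}\cN$ for every $n$. Two iterations yield $A_n\lesssim\cN$. This proves the first assertion and \eqref{eq:F}.

We turn to \eqref{eq:row}. The range $1/\ell\le s\le S$ contributes $O(h\eps\ell^{3/2}\cN)$, and $R'$ contributes $O(h\eps^{19/10}\cN)$. For $s\le1/\ell$, \eqref{eq:voc} gives $u_{n'}=c_{n'}v_{n'}+O(\eps\cN\jb s^{1/4})$. By \eqref{eq:tri}, the elements of $Y$ and $Y^3$ between channels of equal parity are $O(\eps^2)$ and $O(\eps^4)$, so these are negligible. We insert Lemma~\ref{lem:wkb}(b), and remove the term $\cos(\Phi/h)$ by one integration by parts. It remains to evaluate
\[
\int_0^\infty\frac{r_j}{2p}\cos(k\vartheta)\,ds,\qquad j=0,1,3,\quad k=1,3 .
\]

For $j=1,3$, we write the integral as the real part of $\int(r_j/2p)e^{\ii k\vartheta}ds$. We move the path to $[0,\ii c']\cup(\ii c'+[0,\infty))$, where $c'$ is a small constant. Since $\re(\delta/p)\ge c$ in the strip, the horizontal part is $O(e^{-cc'/\delta})$. By Lemma~\ref{lem:conf}(c), the functions $r_j/p$ and $\vartheta$ are respectively even and odd, up to $O(|\sigma|e^{Cc'/\delta})$. On the vertical part the integrand is therefore real up to this error, while $ds$ is imaginary. So both integrals are $O(e^{-c_1/\delta})$, with an absolute constant $c_1>0$. We choose $\eta_0=\min(2c_1/t_0,\,1/10)$. Then the terms with $r_1$ and $r_3$ contribute $O(h\gamma\cN)$.

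For $j=0$, we use $\partial_y\log|\tG'|^2=-2\,\partial_s\arg\tG'$ and subtract the identity $Q_y(s,0)=0$. This gives
\[
r_0=p^2\,\partial_s(\arg\tG'-\arg G')+O(|\sigma|\mathsf g).
\]
Now $\arg\tG'(0)=0$. Also $\sin\arg G'(0)=\sigma b(0)/p(0)$, because the speed of the orbit is $p/b$. Hence
\[
\int_0^\infty\frac{r_0}{2p}\cos\vartheta\,ds=\tfrac12b(0)\,\sigma\,(1+O(\ell)).
\]
Multiplying by $Y_n$ and $Y_{n+1}$ gives the main term of \eqref{eq:row}.
\end{proof}

\begin{lemma}\label{lem:closed}
For $n=1,2$,
\begin{gather}
\frac2h\int f_n\psi_n\,ds=-(c_n+O(\eps\cN))\sin\theta_n+2\alpha\cos\theta_n\bigl(\sqrt n\,c_{n-1}+\sqrt{n+1}\,c_{n+1}\bigr)+O(\gamma\cN),\label{eq:A}\\
\|u_n-c_n\cos\theta_n\,\psi_n\|\lesssim\eps\sqrt{T_n}\,\cN+h^{-1}T_n\|f_n\| .\label{eq:B}
\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta$ solve $L_n\zeta=F_n1_{[0,S]}$ and vanish for $s\ge S$. By \eqref{eq:F}, its amplitudes are $O(\eps\cN)$, and $\|\zeta\|\lesssim\eps\sqrt T\cN$. The function $g=u_n+\zeta$ solves $L_ng=k$, where $k=f_n-F_n1_{(S,\infty)}$. We decompose its amplitudes at $s=0$ as
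\[
\Bigl(c_n+O(\eps\cN),\ \frac2h\int_0^SF_nv_n\Bigr)=A\,(\cos\theta_n,\sin\theta_n)+A'\,(-\sin\theta_n,\cos\theta_n).
\]
Green's formula gives $A'=\frac2h\int k\psi_n$. With \eqref{eq:row} and \eqref{eq:tail}, this is \eqref{eq:A}.

The function $g-A\psi_n$ satisfies the real boundary condition with the angle $\theta_n+\pi/2$. Consider the self-adjoint problem with this condition and the weight $J(s,0)$. By \eqref{eq:theta}, its spectrum is at a distance at least $ch/T_n$ from $E$. Thus $\|g-A\psi_n\|\le Ch^{-1}T_n\|k\|$. Since $A=c_n\cos\theta_n+O(\eps\cN)$, we obtain \eqref{eq:B}.
\end{proof}

\section{Auxiliary operator: isolated eigenvalues}

The estimates above say nothing about resonances that live in the high channels. In this section, we show that these resonances can be avoided. They move faster with $\kappa$ than the levels of channel $2$, and there are not too many of them.

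Let $\Theta$ be smooth and nondecreasing, with $\Theta(x)=0$ for $x\le1/16$ and $\Theta(x)=1$ for $x\ge1/8$. We close channels $0$ and $1$ by defining
\[
P^\flat=P+4h\,\Theta(z/Z)\,\Pi .
\]
This operator does not depend on $\kappa_*$, and its spectrum below $e_2$ is discrete. Its eigenvalues form analytic branches with $\lambda'(\kappa)=-(u,u/r)$, where $u$ is a normalized eigenfunction~\cite[Chapter VII]{Kato}. So the number $N(\kappa)$ of eigenvalues below $E_*$ is nondecreasing.

\subsection{Counting}

\begin{lemma}\label{lem:count}
For $\kappa\in I$, we have $N(\kappa)\le Ch^{-2}$.
\end{lemma}

\begin{proof}
Insert a Neumann condition at $z=1$. For $z<1$ we use $\kappa/r\le U/2+1$. The operator is then bounded below by $-\frac{h^2}{2}\partial_z^2+\frac12P_\perp-1$, which contributes at most $Ch^{-2}$ eigenvalues.

For $z>1$ we use $\kappa/r\le\kappa/z$, and the channels separate. After subtracting $E_*$, the potential is at least $(n-1)h-\kappa/z$ for $n\ge2$, and at least $h-2\kappa/z$ for $n\le1$. Only channels with $n\le1+\kappa/h$ contribute. By comparison with the radial Coulomb problem, channel $n$ contributes at most $1+CT(n+1)^{-1/2}$ eigenvalues. The sum is at most $Ch^{-2}$.
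\end{proof}

Divide $I$ into cells of length $C_0\kappa_0/T$, where $C_0$ is a large constant. The number of cells is $\asymp\delta_0T$. By Lemma~\ref{lem:count}, $N$ increases by only $O(\eps^{-1})$ across at least half of them. We call these cells \emph{good}. Fix a good cell, and take its midpoint as $\kappa_*$.

By \eqref{eq:theta}, $\theta_2(\kappa,E_*)$ increases by more than $3\pi$ across the cell. We can therefore choose the sign of $\psi_2$ and the branch of $\theta_2$ so that the curve $E=\beta(\kappa)$ defined by $\theta_2=0$ starts above $E_*+cD$ and ends below $E_*-cD$. This curve is a Rydberg level of channel $2$, and
\begin{equation}\label{eq:beta}
-\kappa\beta'(\kappa)=(2+o(1))\,h .
\end{equation}

\subsection{Transversality}

\begin{lemma}\label{lem:slope}
Let $\kappa$ be in the cell, let $P^\flat u=\lambda u$ with $\|u\|=1$ and $|\lambda-\beta|\le\gamma_1D$, and put $\omega=\|u_2\|^2$. Then
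\begin{equation}\label{eq:slope}
\frac\kappa h\,(u,u/r)\ge\frac94-\frac\omega4-\frac1{100}.
\end{equation}
Moreover, $\omega=(u,\hat g)^2+o(1)$, where $\hat g$ is the normalization of $I_2\psi_2$ at $E=\beta$. If $|\lambda-\beta|=\gamma_1D$, then $\omega=o(1)$.
\end{lemma}

\begin{proof}
Take $E=\beta$, so that $f=(\lambda-\beta)u-4h\Theta\Pi u$ and $\cN\lesssim T^{-1/2}$. Since $\Pi_2\Pi=0$, Lemma~\ref{lem:comp} shows that the second term contributes only $O(h\eps^{49/10})$ to $\|f_2\|$. By \eqref{eq:B},
\begin{equation}\label{eq:u2}
\|u_2-c_2\psi_2\|\lesssim\eps .
\end{equation}
This gives the formula for $\omega$. If $|\lambda-\beta|=\gamma_1D$, we apply \eqref{eq:A} with $E=\lambda$, where $|\sin\theta_2|\asymp\gamma_1$. We get $|c_2|\lesssim(|\alpha|/\gamma_1+\eps)T^{-1/2}$, and so $\omega=o(1)$.

To prove \eqref{eq:slope}, we may assume that its left-hand side is at most $3$. Then the mass of $u$ in $r\le2S$ is $O(Sh)=o(1)$. Its mass in $\rho\ge2$ is $o(1)$, because $(u,Uu)\le Ch$. Put $x=z/Z$. On functions supported in $x\ge3/2$ we have $P^\flat-\lambda\ge h/4$. The localization formula, with a cutoff on the scale $Z$, shows that the mass in $x\ge2$ is also $o(1)$.

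The virial theorem for dilations in $z$ (cf.~\cite{Weid}) and $\Theta'\ge0$ give $\|h\partial_zu\|^2\ge\kappa(u,z^2r^{-3}u)$. Let $g(x)=\max(1/4,\min(1/(2x),C_1))$, where $C_1\ge4$ is a constant. From $(u,(P^\flat-\lambda)u)=0$ and $e_n-\lambda\ge(n-1)h$, we obtain
\[
\frac\kappa h\,(u,u/r)\ge\sum_{n\ge0}\int\bigl(g+n-1+4\Theta1_{n\le1}\bigr)|\Pi_nu|^2\,dz-o(1).
\]
For $n\ne2$, the factor in parentheses is at least $9/4$. For $n=2$, we use Lemma~\ref{lem:comp} with $S'=S$, together with \eqref{eq:u2} and Lemma~\ref{lem:wkb}(c). They show that $\|\Pi_2u\|^2=\omega+o(1)$, and that the term with $n=2$ is at least $(2-1/200)\,\omega-o(1)$ if $C_1$ is large. This proves \eqref{eq:slope}.
\end{proof}

\begin{lemma}\label{lem:iso}
Each good cell contains an open interval $K$, with $|K|\gtrsim\eps\kappa_0/T$, such that for $\kappa\in K$ the operator $P^\flat$ has at most one eigenvalue, counted with multiplicity, within $\gamma_1D$ of $\beta(\kappa)$.
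\end{lemma}

\begin{proof}
Let $N_\pm(\kappa)$ be the number of eigenvalues below $\beta\pm\gamma_1D$. By \eqref{eq:beta} and Lemma~\ref{lem:slope}, an eigenvalue branch can cross either of these two curves only transversally and downward. So $N_\pm$ are nondecreasing. At the left end of the cell we have $N_\pm\ge N$, and at the right end $N_\pm\le N$. There are thus only $O(\eps^{-1})$ crossings, and some interval $K$ of the stated length contains none.

On $K$, the window contains a constant number $k$ of eigenvalues $\lambda_1,\dots,\lambda_k$. Bessel's inequality gives $\sum\omega_i\le1+o(k)$. If $k\ge2$, then
\[
\frac\kappa h\,\frac d{d\kappa}\sum_{i=1}^k(\beta-\lambda_i)\ge\frac{k-1}4-\frac k{100}-o(k)\ge\frac k{10}.
\]
But the sum is at most $k\gamma_1D$ in absolute value. Hence $|K|\le C\gamma_1\kappa_0/T$, which is impossible for small $h$.
\end{proof}

\subsection{Resolvent estimate}

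Let $\kappa\in K$ and $|\theta_2(\kappa,E)|\le\gamma_2$, so that $|E-\beta|\le C\gamma_2D$. Let $\cG$ be the orthogonal complement of the eigenfunctions of $P^\flat$ in the window of Lemma~\ref{lem:iso}. For $g\in\cG$, there is $w\in\cG$ with
\begin{equation}\label{eq:w}
(P^\flat-E)w=g,\qquad \|w\|\le\frac{2\|g\|}{\gamma_1D},\qquad \cN(w)\lesssim\frac{\|g\|}{\gamma_1D\sqrt T}.
\end{equation}

\begin{lemma}\label{lem:res}
Every $u\in L^2$ satisfies
\[
\|u\|\le CT^{-1/2}|(u,I_2\psi_2)|+C\sup_{g\in\cG,\ \|g\|=1}|(u,g)| .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:A} with $n=2$ to $w$, whose source is $g-4h\Theta\Pi w$. The last term is again negligible by Lemma~\ref{lem:comp}. We obtain
\[
|(g,I_2\psi_2)|\lesssim h\gamma_2\,\cN(w)\lesssim\eps^{\eta/3}\sqrt T\,\|g\| .
\]
Since $\|I_2\psi_2\|\asymp\sqrt T$, the function $I_2\psi_2$ is almost orthogonal to $\cG$. So the window contains exactly one eigenvalue, and its eigenfunction is almost parallel to $I_2\psi_2$. The inequality follows.
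\end{proof}

\section{Existence of BICs}

We can now state the main result. The number $t_0$ is defined in \eqref{eq:t0}.

\begin{theorem}\label{thm:main}
There is a constant $\eta_0>0$ with the following property. Let $0<\eta\le\eta_0/2$, and fix either parity in $z$. For every integer $m$ with $|m|$ sufficiently large, there are at least $|m|^{3/2-o(1)}$ values of $B$ for which $H_m$ has an eigenvalue $\cE\in(\cE_0,\cE_1)$. The eigenfunction has the given parity, and $e^{a|z|}$ times it is square integrable for some $a>0$. As $|m|\to\infty$, these values satisfy
\[
B=(1+o(1))\,\frac{(1+\eta/2)^4}{8t_0^4}\,\frac{\log^4|m|}{|m|^3},\qquad \cE_1-\cE=(1+o(1))\,\frac B{\sqrt{2|m|}} .
\]
\end{theorem}

The proof has two parts. In Section~6.1, we add two sources to the eigenvalue equation, so that it always has a decaying solution. In Section~6.2, we choose $\kappa$ and $E$ so that both sources vanish.

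\subsection{Solvability}

Let $K$ be as in Lemma~\ref{lem:iso}, and assume that
\begin{equation}\label{eq:region}
\kappa\in K,\qquad |\theta_2|\le\gamma_2,\qquad |\sin\theta_1|\ge|\alpha|/2 .
\end{equation}
Put $f^0=J^{-1}I_0(1_{[Z,2Z]}v_0)$ and $f^2=J^{-1}I_2\psi_2$. Given $\nu\in\mathbb R$, we seek a function $u$ and real numbers $\mu_0,\mu_2$ such that
\begin{equation}\label{eq:grushin}
(P-E)u=D\,(\mu_0f^0+\mu_2f^2),\qquad (u,I_2\psi_2)=\nu\,\|\psi_2\|^2 .
\end{equation}
Up to negligible errors, the channel sources are $f_0=D\mu_01_{[Z,2Z]}v_0$, $f_1=0$ and $f_2=D\mu_2\psi_2$.

\begin{lemma}\label{lem:apriori}
Assume \eqref{eq:region}. Every solution of \eqref{eq:grushin} with $u$ in the domain of $P$ satisfies $M:=\cN(u)+|\mu_0|+|\mu_2|\lesssim|\nu|$. If $\nu=1$, then
\begin{align}
T^{-1}\Bigl(\int_Z^{2Z}v_0^2\Bigr)\,\mu_0&=\alpha c_1+O(\gamma),\label{eq:s0}\\
(c_1+O(\eps))\sin\theta_1&=2\sqrt2\,\alpha\cos\theta_1+O(\gamma),\label{eq:s1}\\
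2T^{-1}\|\psi_2\|^2\,\mu_2&=-(1+o(1))\sin\theta_2+O(|\alpha|).\label{eq:s2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Channel $0$.} We test \eqref{eq:chan} with $v_0$, cut off smoothly at $s\asymp h^{-19}$. The cutoff produces an error $O(\eps^{19}\|u\|)$. By \eqref{eq:F} and \eqref{eq:row}, we obtain \eqref{eq:s0} with the error $O(\gamma M)$. In particular $|\mu_0|\lesssim|\alpha|M$. Testing with $\tv_0$ in the same way gives $|c_0|\lesssim\eps M$. Then \eqref{eq:voc} gives $|a_0|+|\ta_0|\lesssim\eps M$ for $s\le4Z$.

For $z\ge3Z$, the function $g=\Pi_0u$ satisfies
\[
-\tfrac{h^2}2g''+(e_0-E-\kappa/z)\,g=O\bigl(z^{-3}\|u(\cdot,z)\|_{L^2(d\rho)}\bigr)+O(h^\infty e^{-z}M).
\]
No nonzero homogeneous solution is square integrable. So $g$ is given by variation of constants from $+\infty$, with a kernel that is $O(\eps^{-3})$. Thus $\|g\|_{L^2(3Z,\infty)}\lesssim\eps^{-3}Z^{-2}\|u\|+h^\infty M$. With Lemma~\ref{lem:comp}, we conclude that
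\begin{equation}\label{eq:u0}
\|u_0\|\lesssim\eps^{1/4}\sqrt T\,M .
\end{equation}

\emph{Channel $2$.} Equation \eqref{eq:A} reads
\[
2T^{-1}\|\psi_2\|^2\mu_2=-(c_2+O(\eps M))\sin\theta_2+O(|\alpha|M),
\]
so $|\mu_2|\lesssim\gamma_2M$. Since $J=1+O(\jb s^{-3})$, we have $(u,I_2\psi_2)=\int u_2\psi_2+O(\|u\|)$. Hence \eqref{eq:B} and the normalization give $c_2=\nu+O(\eps^{3/4}M)$.

\emph{Channel $1$.} Equation \eqref{eq:A} reads
\[
(c_1+O(\eps M))\sin\theta_1=2\sqrt2\,\alpha\nu\cos\theta_1+O(\gamma M).
\]
By \eqref{eq:region}, $|c_1|\lesssim M'$, where $M'=|\nu|+\eps^{\eta/3}M$. From \eqref{eq:voc} and \eqref{eq:B},
\begin{equation}\label{eq:u1}
|a_1|+|\ta_1|\lesssim M'\quad(s\le4Z),\qquad \|u_1\|\lesssim\eps^{-3/4}\sqrt T\,M' .
\end{equation}

\emph{The remaining channels.} Let $\chi_0(s)$ be a smooth cutoff on the scale $Z$, equal to $1$ for $s\le Z/64$ and to $0$ for $s\ge Z/32$. Put
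\[
\tilde u=u-\sum_{n=0}^1I_n\bigl((1-\chi_0)u_n\bigr).
\]
The source $f^0$ cancels in the equation for $\tilde u$, and
\begin{equation}\label{eq:ut}
(P^\flat-E)\tilde u=D\mu_2f^2+J^{-1}\sum_{n=0}^1I_n\bigl([L_n,\chi_0]u_n\bigr)+O(\eps^{23/20}D\sqrt T\,M)
\end{equation}
in $L^2$. The error has two parts. The terms containing $R$ are supported in $s\ge Z/64$, and they are $O(h\eps Z^{-3}(\|u\|+\|Pu\|))$. The term $4h\Theta\Pi\tilde u$ is $O(h\eps^{49/10}(\|u\|+\|Pu\|))$ by Lemma~\ref{lem:comp}, because $\tilde u_0$ and $\tilde u_1$ are negligible for $s\ge Z/32$.

Let $g\in\cG$ with $\|g\|=1$, and pair \eqref{eq:ut} with the function $w$ of \eqref{eq:w}. The first and last terms contribute $O((\gamma_2/\gamma_1)\sqrt TM)$. For the commutators, an integration by parts gives
\[
\Bigl|\int w_n\,[L_n,\chi_0]u_n\,ds\Bigr|=\frac{h^2}2\Bigl|\int\chi_0'\,(u_n'w_n-u_nw_n')\,ds\Bigr|\le Ch\sup_{\operatorname{supp}\chi_0'}\bigl|a_n(u)\,\ta_n(w)-\ta_n(u)\,a_n(w)\bigr| .
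\]
On the support of $\chi_0'$, \eqref{eq:voc}, Lemma~\ref{lem:amp} and the bounds above show that
\[
|a_n(u)|\lesssim M',\qquad |\ta_n(u)|\lesssim|\alpha|M,\qquad |a_n(w)|\lesssim\frac1{\gamma_1D\sqrt T},\qquad |\ta_n(w)|\lesssim\frac{1+|\alpha|/\gamma_1}{D\sqrt T}.
\]
Since $h=DT$, it follows that $|(\tilde u,g)|\lesssim\sqrt TM'$. Also $|(\tilde u,I_2\psi_2)|\lesssim TM'$ by the normalization. Lemma~\ref{lem:res} now gives $\|\tilde u\|\lesssim\sqrt TM'$.

We insert this bound, \eqref{eq:u0}, \eqref{eq:u1} and the bounds for $\mu_0,\mu_2$ into \eqref{eq:N}. The result is $M\lesssim M'=|\nu|+\eps^{\eta/3}M$. Hence $M\lesssim|\nu|$ for small $h$, and \eqref{eq:s0}--\eqref{eq:s2} follow.
\end{proof}

\begin{lemma}\label{lem:solve}
Assume \eqref{eq:region}, and let $a>0$ be small. For $\nu=1$, problem \eqref{eq:grushin} has a unique solution with $e^{a\jb z}u$ in the domain of $P$. It depends continuously on $(\kappa,E)$.
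\end{lemma}

\begin{proof}
Choose $a\le1/2$ with $h^2a^2/2<e_1-E$, and work in the spaces with the weight $e^{a\jb z}$. Without the Coulomb term, $P-E$ is diagonal in the Landau channels. It is invertible on the channels $n\ge1$. On channel $0$ it is injective, and its range is defined by orthogonality to a single cosine or sine. Its index is therefore $-1$.

The Coulomb term is a compact perturbation. Adding two unknowns and one equation, we see that \eqref{eq:grushin} is a Fredholm problem of index $0$. It is injective by Lemma~\ref{lem:apriori} with $\nu=0$, and hence invertible. The operator is norm continuous in $(\kappa,E)$, and so is its inverse.
\end{proof}

\subsection{Vanishing of the sources}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a good cell and its interval $K$. For $\kappa\in K$ and $|\theta_2|\le\gamma_2$, we regard $E$ as a function of $(\kappa,\theta_2)$. Since $e_2-E=(1+o(1))h$ and $e_1-E=o(h)$, \eqref{eq:theta} gives
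\[
-\frac{\partial\theta_1}{\partial\kappa}\asymp\frac{T_1}{\kappa_0},\qquad \frac{\partial\theta_1}{\partial\theta_2}\asymp\frac{T_1}T
\]
in these variables. As $\kappa$ runs through $K$, the phase $\theta_1$ is monotone and changes by $\gtrsim\eps T_1/T=\eps^{-1/2}$. This is much larger than $2\pi$, and much larger than its variation $O(\gamma_2T_1/T)$ with $\theta_2$. So for some integer $j$, the pair $(\kappa,E)$ is a continuous function of $(\theta_1,\theta_2)$ on the rectangle
\[
j\pi+|\alpha|\le\theta_1\le(j+1)\pi-|\alpha|,\qquad |\theta_2|\le\gamma_2,
\]
and \eqref{eq:region} holds there. By Lemma~\ref{lem:solve}, $\mu_0$ and $\mu_2$ are continuous on this rectangle.

On the sides $\theta_2=\pm\gamma_2$, equation \eqref{eq:s2} shows that $\mu_2$ has the sign $\mp$. On the other two sides, \eqref{eq:s1} gives
\[
c_1=2\sqrt2\operatorname{sgn}\alpha+o(1)\qquad\text{and}\qquad c_1=-2\sqrt2\operatorname{sgn}\alpha+o(1),
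\]
respectively. By \eqref{eq:s0}, $\mu_0$ is positive on the first of these sides and negative on the second. The Poincar\'e--Miranda theorem~\cite{Miranda} provides a point of the rectangle at which $\mu_0=\mu_2=0$. There $(P-E)u=0$, and $u\ne0$ by the normalization.

We have found an eigenvalue $E=e_1-(1+o(1))h\eps\in(e_0,e_1)$ for some $\kappa$ in the interior of each good cell. The number of good cells is at least $c\delta_0T=|m|^{3/2-o(1)}$. Finally, $B=h^3/\kappa^2$ and $\cE_1-\cE=(B/h)(e_1-E)$, so the asymptotic formulas follow from \eqref{eq:k0}.
\end{proof}

\noindent{\bf Remark}: The interference is visible in \eqref{eq:s0} and \eqref{eq:s1}. To leading order, the level of channel $2$ radiates through channel $1$, with an amplitude proportional to $\alpha^2\cot\theta_1$. This amplitude changes sign between two consecutive Rydberg levels of channel $1$, where their contributions cancel.

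\section{Conclusion}

We have proved that the hydrogen atom in a uniform magnetic field has bound states in the continuum that are not protected by angular momentum or parity, as Friedrich and Wintgen predicted. They occur in every sector with sufficiently large $|m|$, at field strengths that tend to zero as $|m|\to\infty$. By scaling, the same holds for every hydrogen-like ion with a fixed nucleus. The proof rests on a lower bound for the splitting of a classical orbit, a first-order description of the exact channel couplings, and the isolation of one Rydberg level from the resonances of all higher channels.

The threshold for $|m|$ is not explicit, and the method gives no information for small $|m|$. It also leaves open whether a single sector has BICs at infinitely many field strengths, and whether BICs can occur above $\cE_1$, where at least two channels are open.

\end{document}
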